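\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\uw}{\underline{w}}
\newcommand{\oC}{\overline{C}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\ps}{\par\smallskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
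\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{theointro}{Theorem}
\newtheorem{corointro}{Corollary}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{subsection}

\begin{document}

\title[A parity law for level $1$ cusp forms]{A parity law for level $1$
algebraic cusp forms on $\GL_3$ and $\GL_4$, without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a level $1$ cuspidal algebraic automorphic representation of
$\PGL_3$ or $\PGL_4$ over $\Q$ cannot have distinct weights which are all
congruent modulo $2$. The weights are arbitrarily large, and no self-duality is
assumed. For $\PGL_3$ this proves the conjecture of Ash and Pollack for one half
of the weights, and completes the list of the weights which occur in level $1$.
In even motivic weight, it shows that the root number of such a representation
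with distinct weights is always $+1$, as Arthur proved for the self-dual ones.

We obtain this by showing that the principal congruence subgroups of level $2$
of $\SL_3(\Z)$ and $\SL_4(\Z)$ have no cohomology at all in the corresponding
coefficient systems. A $2$-adic descent reduces all the weights at once to one
linear system over $\F_2$ in each rank, which we solve by hand.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection{Counting level one algebraic cusp forms}

Let $\pi$ be a cuspidal automorphic representation of $\PGL_m$ over $\Q$. We use
the terminology of Chenevier and Ta\"ibi \cite[\S 1.2]{CT}. Thus $\pi$ has
\emph{level $1$} if it is unramified at all primes, and it is \emph{algebraic}
if the eigenvalues $w_1\geq\dots\geq w_m$ of the infinitesimal character of
$\pi_\infty$ lie in $\frac12\Z$ and have integral differences. The $w_i$ are the
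\emph{weights} of $\pi$. They satisfy $w_i=-w_{m+1-i}$, and $2w_1$ is the
\emph{motivic weight} of $\pi$. Problem 1 of \cite{CT} asks for the number
$\rN(\uw)$ of level $1$ algebraic $\pi$ with given weights $\uw=(w_i)$, and for
the number $\rN^\bot(\uw)$ of self-dual ones among them.\ps

Much more is known about the second number than about the first. For regular
$\uw$, Arthur's classification \cite{Art} relates $\rN^\bot(\uw)$ to
multiplicities of discrete series of classical groups, and the trace formula
computes those \cite{CR,Tai}. This is carried out in \cite{CT} for all
$m\leq 16$. A representation which is not self-dual is invisible to this method.
Weil's explicit formula does apply to it, and has led to non-existence theorems
in small weight \cite{Mil,CL,CT}, such as the classification in motivic weight
$\leq 22$. But as far as we know, for each $m\geq 3$ the number $\rN(\uw)$ has
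been determined for only finitely many regular $\uw$, if we leave aside the
weights which are incompatible with a trivial central character.\ps

The first case is $m=3$, where $\uw=(w,0,-w)$ for an integer $w\geq 0$. The
Gelbart--Jacquet lift \cite{GJ} of an eigenform in $\rS_{w+1}(\SL_2(\Z))$ has
these weights. Ash and Pollack \cite{AP} conjectured that there is nothing else.

\begin{conj}[Ash--Pollack]
For all $w\geq 1$ we have $\rN(w,0,-w)=\dim \rS_{w+1}(\SL_2(\Z))$.
\end{conj}

Their evidence is a machine computation of the cohomology of $\SL_3(\Z)$ in a
finite range of weights; see also \cite[\S 5.9]{Zig}.

\subsection{Non-existence results in unbounded weight}

Here is our main result. We denote by $K_m(2)$ the kernel of
$\GL_m(\Z_2)\rightarrow\GL_m(\F_2)$.

\begin{theointro}\label{thm1}
Assume $m=3$ or $4$. Let $\pi$ be a cuspidal algebraic automorphic
representation of $\PGL_m$ over $\Q$ with distinct weights. Assume that $\pi_p$
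is unramified for all odd primes $p$ and that $\pi_2^{K_m(2)}\neq 0$. Then the
weights of $\pi$ are not all congruent modulo $2$. In particular:
\begin{itemize}
\item[(i)] $\rN(w,0,-w)=0$ for every even integer $w>0$,
\item[(ii)] $\rN(a,b,-b,-a)=0$ for all integers $a>b>0$ with
$a\equiv b \bmod 2$.
\end{itemize}
\end{theointro}

Assertion (i) is the Ash--Pollack conjecture for all even $w$. We do not prove
the conjecture for odd $w$. However, for all but six odd values of $w$ it
predicts a nonzero number, so we can say exactly which weights occur.

\begin{corointro}\label{cor1}
{\rm (i)} For $w\geq 0$, we have $\rN(w,0,-w)\neq 0$ if, and only if, $w$ is odd,
$w\geq 11$ and $w\neq 13$.

{\rm (ii)} For integers $a>b>0$ with $a-b\geq 14$, we have
$\rN(a,b,-b,-a)\neq 0$ if, and only if, $a-b$ is odd.
\end{corointro}

For self-dual $\pi$, assertions (i) and (ii) of Theorem \ref{thm1} have a known
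explanation. Such a $\pi$ would be orthogonal with root number $-1$, which is
excluded by \cite[Thm. 1.5.3]{Art}; see \cite[Prop. 1.8]{CR}. That argument
gives nothing if $\pi$ is not self-dual. Its conclusion holds nonetheless.

\begin{corointro}\label{cor2}
Let $\pi$ be a level $1$ cuspidal algebraic automorphic representation of
$\PGL_m$, with $m\leq 4$, having distinct weights and even motivic weight. Then
the root number of $\pi$ is $+1$.
\end{corointro}

The group $\SO_6$ is the first split semisimple classical group without discrete
series, hence the first one to which the trace formula method of \cite{CT} does
not apply. As it is isogenous to $\SL_4$, we also obtain a two-parameter family
of irregular weights for which $\rN^\bot$ is known.

\begin{corointro}\label{cor3}
We have $\rN^\bot(a,b,0,0,-b,-a)=0$ for all even integers $a>b>0$.
\end{corointro}

Theorem \ref{thm1} really is a statement about small rank and small level. It
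becomes false for $m=7$, and it becomes false for $m=3$ if the level $2$ is
replaced by $4$: see \S\ref{limits}.

\subsection{Acyclic coefficient systems}

Let $\Gamma_m$ be the kernel of $\GL_m(\Z)\rightarrow\GL_m(\F_2)$, and set
$\Gamma_m^+=\Gamma_m\cap\SL_m(\Z)$. For a dominant weight
$\lambda=(\lambda_1\geq\dots\geq\lambda_m)$ in $\Z^m$, let $V_\lambda$ be the
irreducible representation of $\GL_m$ over $\Q$ with highest weight $\lambda$.
We say that $\lambda$ is \emph{alternating} if $\lambda_i-\lambda_{i+1}$ is odd
for all $i$. This property is preserved when $V_\lambda$ is dualized or twisted
by $\det$. Theorem \ref{thm1} is a consequence of the following one.

\begin{theointro}\label{thm2}
Assume $m=3$ or $4$. For any alternating $\lambda$ and any group $\Gamma'$ with
$\Gamma_m^+\subset\Gamma'\subset\GL_m(\Z)$, we have $\rH^i(\Gamma',V_\lambda)=0$
for all $i\geq 0$.
\end{theointro}

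If $V_\lambda$ is not self-dual as a representation of $\SL_m$, the cuspidal
cohomology vanishes at every level by a theorem of Borel and Wallach
\cite[II.6.12]{BW}. The point of Theorem \ref{thm2} is the self-dual case, where
there is no such local obstruction. The boundary and Eisenstein cohomology of
$\SL_3(\Z)$ was computed for all $\lambda$ by Bajpai, Harder, Horozov and Moya
Giusti \cite{BHHM}. As they point out, this only gives lower bounds for the full
cohomology when $V_\lambda$ is self-dual. For alternating $\lambda$ the boundary
cohomology of $\SL_3(\Z)$ is zero, and the possibility of inner cohomology is
left open in \cite[\S 4.9]{Hor}.\ps

{\bf The strategy.} The two top cohomology groups of $\Gamma_m^+$ are described
by modular symbols, as in the computations of \cite{AAC,AP}. In the top degree,
such a symbol attaches a vector of $V_\lambda$ to each basis of $\Z^m$. We make
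it integral and reduce it modulo $2$. Two observations then remove the dependence
on $\lambda$.

First, $\Gamma_m$ contains the sign changes in every basis of $\Z^m$. They act
trivially modulo $2$. But before reduction they force the value of a symbol to
lie in the sum of the even weight spaces for that basis, and this constraint
survives the reduction.

Second, for alternating $\lambda$, a suitable reduction of $V_\lambda$ is, up to
a power of $\det$, the tensor product of the Steinberg representation of $\GL_m$
in characteristic $2$ and of a Frobenius twist. All the weights of a Frobenius
twist are even, so the constraint only involves the first factor.

We are left with one finite complex over $\F_2$ for each $m$
(\S\ref{secsymb}). We prove in \S\ref{secfinite} that it is exact, and conclude
by Nakayama's lemma. The proofs of Theorems \ref{thm1} and \ref{thm2} use no
computer, no trace formula and no ${\rm L}$-function.\ps

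Passing to level $p$ so as to trivialize a coefficient system modulo $p$ is a
classical device \cite{AS}. Calegari and Dunfield \cite{CD}, and Boston and
Ellenberg \cite{BE}, deduced the vanishing of cohomology along an infinite tower
of $3$-manifolds from a finite amount of $p$-adic information. Our argument has
a similar flavour, with the weight varying instead of the level.\ps

{\bf A simple example.} For $m=3$ the Steinberg representation is $\pgl_3$, and
the constraint says that the value of a symbol at a basis is diagonal in that
basis. The three-term relation compares three bases which differ only inside a
plane. The projectors attached to the three bases of $\F_2^2$ are linearly
independent modulo scalars. So each of the three values is scalar on that plane,
and the symbol vanishes. This already proves Theorem \ref{thm1} for $m=3$. For
$m=4$ the cusp forms do not contribute to the top degree, and we have to
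understand the relations between the three-term relations.

\section{Modular symbols of level $2$ and their reduction modulo $2$}
\label{secsymb}

In this section $m$ is $3$ or $4$. We write $\Gamma=\Gamma_m$,
$\Gamma^+=\Gamma_m^+$ and $\nu=m(m-1)/2$.

\subsection{Brief review of the dualizing module}\label{review}

Let $(v_1,\dots,v_m)$ be a basis of $\Z^m$. It defines a \emph{frame}
$\{\pm v_1,\dots,\pm v_m\}$ and a \emph{triangle}
$\{\pm(v_1+v_2),\pm v_1,\dots,\pm v_m\}$, which we view as simplices whose
vertices are pairs $\pm v$. (Triangles are called augmented frames in
\cite{CP}.) A triangle contains exactly three frames, which we call its
\emph{sides}. Let $I_0$ and $I_1$ be the groups of oriented chains generated by
the frames and by the triangles. The map $\partial: I_1\rightarrow I_0$ sends the
triangle above to
$$[v_1,v_2,v_3,\dots]-[v_1,v_1+v_2,v_3,\dots]-[v_1+v_2,v_2,v_3,\dots].$$
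Let $D$ be the top reduced homology group of the Tits building of $\GL_m(\Q)$.
It is a free abelian group. We use two results about it.\ps

-- (Bykovski\u{\i} \cite{Byk}, see \cite[Thm. B and \S 2.3]{CP}) There is an
exact sequence of $\GL_m(\Z)$-modules
$I_1\overset{\partial}{\rightarrow} I_0\rightarrow D\rightarrow 0$.\ps

-- (Borel--Serre \cite[Thm. 11.4.2]{BS}) For any $\Q[\Gamma^+]$-module $V$ and
any $i\in\Z$ we have $\rH^{\nu-i}(\Gamma^+,V)\simeq \rH_i(\Gamma^+,D\otimes V)$.
\ps

For a $\Gamma$-module $W$, set $C^j(W)=\Hom_\Gamma(I_j,W)$ for $j=0,1$. Let
$Z^1(W)$ be the subgroup of elements of $C^1(W)$ which vanish on $\ker\partial$.
Composition with $\partial$ defines a map $d: C^0(W)\rightarrow Z^1(W)$. Set
$$\sigma=(3,2,1)\ \text{ if } m=3,\qquad \sigma=(3,2,1,0)\ \text{ if } m=4.$$

\begin{lemm}\label{lemdual}
Assume that $d: C^0(V_{\sigma+2\mu})\rightarrow Z^1(V_{\sigma+2\mu})$ is
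bijective for all dominant $\mu$. Then $\rH^i(\Gamma^+,V_\lambda)=0$ for all
alternating $\lambda$ and all $i\geq\nu-1$.
\end{lemm}

\begin{proof}
Set $X^i(V)=\Ext^i_{\Q[\Gamma]}(D\otimes\Q,V)$. Frames have finite stabilizers,
so $I_0\otimes\Q$ is a projective $\Q[\Gamma]$-module. As
$Z^1(V)=\Hom_\Gamma(\partial I_1,V)$, the kernel and the cokernel of $d$ are
$X^0(V)$ and $X^1(V)$.

We claim that $X^0(V_\lambda)=X^1(V_\lambda)=0$ for all alternating $\lambda$.
If $\lambda_1$ is odd then $\lambda=\sigma+2\mu$ with $\mu$ dominant, and this is
the assumption. Assume $\lambda_1$ is even. For $m=3$, the element $-1$ of
$\Gamma$ acts by $-1$ on $V_\lambda$ and trivially on the $I_j$, so
$C^j(V_\lambda)=0$. For $m=4$ we use the automorphism $g\mapsto {}^tg^{-1}$ of
$\Gamma$. It preserves the isomorphism class of $D$, since taking orthogonal
subspaces is an automorphism of the building. It exchanges $V_\lambda$ and its
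dual, whose highest weight has the odd first coordinate $-\lambda_4$. This
proves the claim.

Finally, $X^i(V_\lambda)\oplus X^i(V_\lambda\otimes\det)$ is isomorphic to
$\Ext^i_{\Q[\Gamma^+]}(D\otimes\Q,V_\lambda)$. This space is dual to
$\rH_i(\Gamma^+,D\otimes V_\lambda^\vee)\simeq
\rH^{\nu-i}(\Gamma^+,V_\lambda^\vee)$.
\end{proof}

\subsection{Reduction modulo $2$}\label{reduction}

Let $U$ be an $\F_2$-vector space of dimension $m$. A \emph{frame} of $U$ is a
decomposition of $U$ as a direct sum of lines, or equivalently an unordered
basis. A \emph{triangle} of $U$ is a decomposition of $U$ as the direct sum of a
plane $\Pi$ and of $m-2$ lines. We write it $(\Pi;v_3,\dots,v_m)$, the order of
the $v_i$ being irrelevant. Its three \emph{sides} are the frames obtained by
choosing one of the three unordered bases of $\Pi$.

Let $M$ be a representation of the \emph{algebraic group} $\GL(U)$. A
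decomposition $\delta$ of $U$ as $U_1\oplus\dots\oplus U_r$ defines a torus
$\mathbb{G}_m^r$ in $\GL(U)$. So it defines a grading of $M$ by $\Z^r$, whose
$i$-th coordinate we call the \emph{degree in $U_i$}. Let $M^\delta$ be the sum
of the graded pieces of $M$ whose $r$ degrees are even. If $\varphi$ is a side of
the triangle $\tau$, we have $M^\varphi\subset M^\tau$. We may thus set
$$\oC^0(M)=\bigoplus_{\varphi\ {\rm frame}}M^\varphi,\qquad
\oC^1(M)=\bigoplus_{\tau\ {\rm triangle}}M^\tau,\qquad
(dF)(\tau)=\sum_{\varphi\ \text{side of}\ \tau}F(\varphi).$$

For dominant $\lambda$, let $\nabla_\lambda$ be the induced (or dual Weyl) module
of highest weight $\lambda$ of the group scheme $\GL_m$ over $\Z$. It is a
lattice in $V_\lambda$ and its formation commutes with base change
\cite[II.8]{Jan}. In the rest of this section we take $U=\F_2^m$ and
$$W=\nabla_\lambda\otimes\Z_{(2)},\qquad M=W/2W=\nabla_\lambda(U).$$
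The group $\Gamma$ acts trivially on $M$.

\begin{lemm}\label{lemred}
The $\Z_{(2)}$-modules $C^0(W)$ and $C^1(W)$ are free of finite rank. Reduction
modulo $2$ induces isomorphisms $C^j(W)/2C^j(W)\simeq\oC^j(M)$ which commute
with $d$.
\end{lemm}

\begin{proof}
A frame (resp. triangle) of $\Z^m$ reduces to a frame (resp. triangle) of $U$,
compatibly with sides. All of them are obtained in this way, since
$\GL_m(\Z)\rightarrow\GL_m(\F_2)$ is onto. Two frames with the same reduction
are defined by bases which are congruent modulo $2$, so they are in the same
$\Gamma$-orbit. The same holds for triangles, because any two of the three
coplanar vertices may be taken as $\pm v_1$ and $\pm v_2$. So the
$\Gamma$-orbits are indexed by the frames and the triangles of $U$.

The vertices of a frame or of a triangle are distinct modulo $2$. An element of
$\Gamma$ which stabilizes it therefore fixes each vertex, and preserves its
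orientation. In the basis $(v_i)$, this stabilizer $\Delta$ is thus the group of
diagonal matrices with entries $\pm 1$, the first two entries being equal in the
case of a triangle. It follows that $C^j(W)$ is the direct sum of the modules
$W^\Delta$, over representatives of the orbits.

The module $W$ is the direct sum of its weight spaces for the diagonal torus in
the basis $(v_i)$. It is torsion-free, and $\Delta$ acts on each weight space by
a character with values $\pm 1$. So $W^\Delta$ is the sum of the weight spaces
for which this character is trivial. This is a direct summand of $W$ with
reduction $M^\delta$, where $\delta$ is the corresponding frame or triangle of
$U$. Lastly, the reduction of the value of a cochain depends neither on the
orientation nor on the representative of the orbit, since $\Gamma$ acts trivially
on $M$. This gives the compatibility with $d$.
\end{proof}

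\subsection{Two families of relations}

Let $H$ be an $\F_2$-vector space of dimension $3$. Its triangles are the
$(\ker\xi;q)$ with $q\in H$, $\xi\in H^*$ and $\xi(q)=1$. We denote such a
triangle simply by $(q,\xi)$; there are $28$ of them. A \emph{flag} of $H$ is a
pair of nonzero elements $u\in H$ and $\eta\in H^*$ with $\eta(u)=0$. It defines
a set of $8$ triangles
$$T(u,\eta)=\{(q,\xi)\ |\ \xi(q)=\xi(u)=\eta(q)=1\}.$$

\begin{defi}
For a representation $M$ of $\GL(U)$, let $\oZ^1(M)$ be the space of $G$ in
$\oC^1(M)$ satisfying the following relations.

For $m=3$, and every flag $(u,\eta)$ of $U$:
\begin{equation}\label{R1}
\sum_{(q,\xi)\in T(u,\eta)}G(q,\xi)=0.
\end{equation}

For $m=4$, and every decomposition $U=H\oplus\F_2\,p$, the function
$(q,\xi)\mapsto G(\ker\xi;p,q)$ on the triangles of $H$ satisfies \eqref{R1} for
all flags of $H$. Moreover, for every decomposition $U=\Pi\oplus\Pi'$ into two
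planes:
\begin{equation}\label{R2}
\sum_{\{p,q\}\ \text{\rm basis of}\ \Pi'}G(\Pi;p,q)=
\sum_{\{x,y\}\ \text{\rm basis of}\ \Pi}G(\Pi';x,y).
\end{equation}
\end{defi}

\begin{lemm}\label{lemrel}
For $W$ and $M$ as in \S\ref{reduction}, the reduction of any element of
$Z^1(W)$ lies in $\oZ^1(M)$. In particular we have
$d\,\oC^0(M)\subset\oZ^1(M)$.
\end{lemm}

\begin{proof}
Let $G$ be in $Z^1(W)$. It factors through $\partial I_1$, which is a direct
summand of the abelian group $I_0$ because $D$ is free. So we have
$G=\Phi\circ\partial$ for some additive map $\Phi: I_0\rightarrow W$, not
necessarily equivariant. Call a finite set of triangles of $\Z^m$ \emph{closed}
if each frame is a side of an even number of them. The sum of the values of $G$
on a closed set is then zero modulo $2$. It remains to lift each relation to a
closed set.

Consider \eqref{R1} for $m=3$. Choose a basis $(e,a,b)$ of $\Z^3$ such that $a$
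and $b$ reduce to the two nonzero vectors of $\ker\eta$ other than $u$. For
$i,j\in\{0,1\}$ set $q_{ij}=e+ia+jb$, and consider the triangles (we omit the
signs $\pm$)
$$A_{ij}=\{a,\,q_{0j},\,q_{1j},\,q_{i,1-j}\},\qquad
B_{ij}=\{b,\,q_{i0},\,q_{i1},\,q_{1-i,j}\}.$$
Among the sides of the four $A_{ij}$, each frame $\{a,q_{i0},q_{i'1}\}$ occurs
twice, and each frame made of three of the four $q_{ij}$ occurs once. The
analogous statement holds for the $B_{ij}$, so these eight triangles form a
closed set. Their reductions are distinct. In each of them the plane does not
contain $u$, and $\eta$ takes the value $1$ on the remaining vector. So they are
the eight elements of $T(u,\eta)$. For $m=4$, we adjoin to all these triangles a
fourth basis vector lifting $p$.

For \eqref{R2}, choose a basis $(x,y,p,q)$ of $\Z^4$ lifting bases of $\Pi$ and
$\Pi'$. Remove any one vertex from $\{x,y,x+y,p,q,p+q\}$. The six triangles so
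obtained reduce to those in \eqref{R2}, and each of their nine sides occurs
twice.

The last assertion follows from the first one and Lemma \ref{lemred}.
\end{proof}

\subsection{Descent to a single weight}

Set $S(U)=\nabla_\sigma(U)$. Its restriction to $\SL(U)$ is the Steinberg
representation in characteristic $2$, of dimension $8$ for $m=3$ and $64$ for
$m=4$. The following finite statement will be proved in \S\ref{secfinite}.

\begin{theo}\label{thmfinite}
If $\dim U$ is $3$ or $4$, the map $d:\oC^0(S(U))\rightarrow\oZ^1(S(U))$ is
bijective.
\end{theo}

\begin{prop}\label{proptop}
We have $\rH^i(\Gamma^+,V_\lambda)=0$ for all alternating $\lambda$ and all
$i\geq\nu-1$.
\end{prop}

\begin{proof}
We check the assumption of Lemma \ref{lemdual}. Take $\lambda=\sigma+2\mu$ with
$\mu$ dominant, and let $W$ and $M$ be as in \S\ref{reduction}. A theorem of
Andersen and Haboush (\cite{And,Hab}, see \cite[Prop. II.3.19]{Jan}) gives an
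isomorphism of representations of $\GL(U)$
$$M\simeq S(U)\otimes M',$$
where $M'$ is the Frobenius twist of $\nabla_\mu(U)$. (The theorem applies to
$\SL(U)$, for which $\sigma$ is the half-sum of the positive roots, and the
center of $\GL(U)$ acts on both sides by the same character.) For any
decomposition $\delta$ of $U$, all the degrees occurring in $M'$ are even. We
thus have $M^\delta=S(U)^\delta\otimes M'$. So the map
$d:\oC^0(M)\rightarrow\oZ^1(M)$ is obtained from that of Theorem \ref{thmfinite}
by tensoring with the vector space $M'$, and it is bijective.

By Lemma \ref{lemred}, $d$ is injective on $C^0(W)$, since it is a map of free
$\Z_{(2)}$-modules of finite rank which is injective modulo $2$. Let $G$ be in
$Z^1(W)$. By Lemmas \ref{lemred} and \ref{lemrel}, there is $F$ in $C^0(W)$ with
$G-dF=2G'$ and $G'\in C^1(W)$. As $W$ is torsion-free, $G'$ is in $Z^1(W)$. We
have proved
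$$Z^1(W)=d\,C^0(W)+2Z^1(W),$$
and Nakayama's lemma gives $Z^1(W)=d\,C^0(W)$. There are only finitely many
orbits of frames and triangles, so $C^0$ and $Z^1$ commute with $-\otimes\Q$.
This concludes the proof.
\end{proof}

\section{Exactness of the finite complex}\label{secfinite}

In this section we prove Theorem \ref{thmfinite}. All vector spaces are over
$\F_2$.

\subsection{A polynomial model}\label{model}

In the polynomial algebra $\Sym(U\oplus U\oplus U)$, denote by $v'$, $v''$ and
$v'''$ the three copies of a vector $v\in U$, and set
$$[a]=a',\qquad
[ab]=\begin{vmatrix}a'&b'\\a''&b''\end{vmatrix},\qquad
[abc]=\begin{vmatrix}a'&b'&c'\\a''&b''&c''\\a'''&b'''&c'''\end{vmatrix}.$$
The representation $S(U)$ is the span of the products $[abc][ef][g]$. Given an
ordered basis of $U$, we obtain a basis of $S(U)$ by letting $abc$, $ef$ and $g$
be the columns of the semistandard tableaux of shape $(3,2,1)$. See
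\cite[\S 8.1]{Ful} and \cite[\S\S 4.5, 4.8]{Gre} for these classical facts.

Let $H$ be of dimension $3$. We write $\pgl(H)$ for the quotient of
${\rm End}(H)=H\otimes H^*$ by the scalars. As $\Lambda^3H=\F_2$, we may view
$e\wedge f$ as a linear form on $H$. The formula
\begin{equation}\label{isopgl}
g\otimes(e\wedge f)\longmapsto [ef][g]
\end{equation}
defines an isomorphism from $\pgl(H)$ onto the span of the $[ef][g]$. Indeed, it
sends the identity to a determinant with two equal rows, and the target has
dimension $8$. Multiplying by the $3\times 3$ determinant, we get
$S(H)\simeq\pgl(H)\otimes\det^2$ as representations of $\GL(H)$. As a
consequence, $S(H)^\delta$ is the image in $\pgl(H)$ of the endomorphisms which
are block diagonal with respect to $\delta$.

The trace pairing identifies the dual of $\pgl(H)$ with the space $\ssl(H)$ of
endomorphisms of trace $0$. The identity has trace $1$, so the natural map
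$\ssl(H)\rightarrow\pgl(H)$ is bijective.

\subsection{Dimension $3$}\label{dim3}

Assume $U=H$ has dimension $3$, and identify $S(H)$ with $\pgl(H)$. There are
$28$ frames and $28$ triangles, so we have $\dim\oC^0=56$ and $\dim\oC^1=112$.
Given a basis $(e_1,e_2,e_3)$ of $H$, we denote by $E_{ij}$ the elementary
matrices, and for $i\neq j$ we set
$$N_{ij}=E_{ii}+E_{ij}+E_{ji}+E_{jj}=(e_i+e_j)\otimes(e_i^*+e_j^*).$$

\begin{lemm}\label{leminj}
The map $d$ is injective on $\oC^0(S(H))$.
\end{lemm}

\begin{proof}
Assume $dF=0$ and let $(e_1,e_2,e_3)$ be any basis. Consider the values of $F$
at the three frames
$$\{e_1,e_2,e_3\},\qquad\{e_1,e_1+e_2,e_3\},\qquad\{e_1+e_2,e_2,e_3\}.$$
Represent them by endomorphisms vanishing on $e_3$. These endomorphisms have sum
zero and preserve the plane $\langle e_1,e_2\rangle$. Modulo scalars, their
restrictions to this plane are respectively multiples of
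$$\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
\begin{pmatrix}1&1\\0&0\end{pmatrix},\qquad
\begin{pmatrix}1&0\\1&0\end{pmatrix}.$$
These three matrices and the identity are linearly independent. So the diagonal
matrix $F(\{e_1,e_2,e_3\})$ has the same eigenvalue on $e_1$ and on $e_2$.
Permuting the basis, we see that it is scalar, that is, zero in $\pgl(H)$.
\end{proof}

\begin{lemm}\label{lemder}
Let $\phi$ be a linear endomorphism of ${\rm End}(H)$ with $\phi(1)=0$. Assume
that for each idempotent $P$ of rank $1$ we have
\begin{equation}\label{offdiag}
P\phi(P)P=0\qquad\text{and}\qquad(1-P)\phi(P)(1-P)=0.
\end{equation}
Then $\phi=[Y,-]$ for some $Y$ in ${\rm End}(H)$.
\end{lemm}

\begin{proof}
Condition \eqref{offdiag} is equivalent to $[P,\phi(P)]=\phi(P)$. It holds for
the maps $[Y,-]$, so we are free to subtract such a map from $\phi$.

By \eqref{offdiag}, the nonzero entries of $\phi(E_{ii})$ are off the diagonal,
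in row $i$ or column $i$. As $\sum_i\phi(E_{ii})=0$, the matrices $\phi(E_{ii})$
and $\phi(E_{jj})$ have the same entry $y_{ij}$ in position $(i,j)$, for
$i\neq j$. Subtracting $[\sum_{i\neq j}y_{ij}E_{ij},-]$, we may assume
$\phi(E_{ii})=0$ for all $i$.

Set $A=\phi(E_{12})$. The idempotents $P=E_{11}+E_{12}$ and $Q=E_{22}+E_{12}$
both have image $A$ under $\phi$, so $[P,A]=[Q,A]=A$. Hence $A$ commutes with
$P+Q=E_{11}+E_{22}$, and it is block diagonal. Then $A=[P,A]$ is the bracket of
$P$ with a matrix in the upper $2\times2$ block. These brackets form the plane
spanned by $E_{12}$ and $N_{12}$. By symmetry, for all $i\neq j$ we may write
$$\phi(E_{ij})=a_{ij}E_{ij}+b_{ij}N_{ij}.$$

Take now $P=E_{11}+E_{12}+E_{13}$. By \eqref{offdiag}, $\phi(P)$ sends the vector
$e_1+e_3$ of $\ker P$ into $\F_2\,e_1$. Its image is $a_{13}e_1+b_{12}(e_1+e_2)$,
so $b_{12}=0$. By symmetry, all the $b_{ij}$ vanish.

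Take finally $P=\sum_{i,j}E_{ij}$, which is an idempotent of rank $1$. We have
$\phi(P)=\sum_{i\neq j}a_{ij}E_{ij}$, and \eqref{offdiag} gives
$(e_i^*+e_j^*)\,\phi(P)\,(e_k+e_l)=0$ for all $i,j,k,l$. For $(k,l)=(i,j)$ we
get $a_{ij}=a_{ji}$. For $(i,j,k,l)=(1,2,1,3)$ we then get
$a_{23}=a_{12}+a_{13}$. So $\phi=[Y,-]$ with $Y={\rm diag}(0,a_{12},a_{13})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfinite} in dimension $3$]
Identify the triangle $(q,\xi)$ with the rank $1$ idempotent $P=q\otimes\xi$, and
consider
$$\kappa:\oC^1(S(H))\longrightarrow\pgl(H)\otimes\pgl(H),\qquad
G\longmapsto\sum_PG(P)\otimes P.$$
For a flag $(u,\eta)$ we have $\tr((u\otimes\eta)P)=\eta(q)\xi(u)$. So
\eqref{R1} says that the contraction of $\kappa(G)$ with $u\otimes\eta$, in the
second factor, is zero. The elements $u\otimes\eta$ span $\ssl(H)$, as they
include the $E_{ij}$ and the $N_{ij}$ for $i\neq j$. We thus have
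$\oZ^1(S(H))=\ker\kappa$.

A linear form on $\pgl(H)\otimes\pgl(H)$ may be written uniquely as
$X\otimes X'\mapsto\tr(X\phi(X'))$ with $\phi:\pgl(H)\rightarrow\ssl(H)$ linear.
It vanishes on the image of $\kappa$ if, and only if, $\tr(X\phi(P))=0$ for every
rank $1$ idempotent $P$ and every $X$ commuting with $P$. This is condition
\eqref{offdiag}. By Lemma \ref{lemder} these linear forms make up a space of
dimension $\leq 8$. So $\kappa$ has rank $\geq 64-8=56$, and
$\dim\oZ^1(S(H))\leq 112-56=56$. By Lemmas \ref{lemrel} and \ref{leminj}, the
image of $d$ is a subspace of $\oZ^1(S(H))$ of dimension $56$.
\end{proof}

\subsection{Dimension $4$}

Assume now $\dim U=4$. In a decomposition of $U$, the degree of a nonzero
homogeneous element of $S(U)$ is at most $3$ in a line, and at most $5$ in a
plane. The total degree is $6$. It follows that:\ps

-- for a frame $\varphi$, the degrees occurring in $S(U)^\varphi$ are the
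permutations of $(2,2,2,0)$;\ps

-- for a triangle $\tau=(\Pi;p,q)$, the degrees in $(p,q)$ occurring in
$S(U)^\tau$ are $(0,2)$, $(2,0)$ and $(2,2)$.\ps

\emph{Step 1: removing the components of degree $0$.} Fix a decomposition
$U=H\oplus\F_2\,p$. The part of $S(U)$ of degree $0$ in $p$ is $S(H)$. For $F$ in
$\oC^j(S(U))$ we define $F_{p,H}$ in $\oC^j(S(H))$ as follows: adjoin $p$ to a
frame or triangle of $H$, evaluate $F$, and take the component of degree $0$ in
$p$. This operation commutes with $d$ and sends $\oZ^1(S(U))$ to $\oZ^1(S(H))$.
The description of $S(U)^\varphi$ above shows that
$$\oC^0(S(U))\longrightarrow\bigoplus_{(p,H)}\oC^0(S(H)),\qquad
F\longmapsto(F_{p,H})$$
is an isomorphism. By Lemma \ref{leminj}, $d$ is thus injective on $\oC^0(S(U))$.

Let $G$ be in $\oZ^1(S(U))$. By \S\ref{dim3}, there is $F$ in $\oC^0(S(U))$ with
$dF_{p,H}=G_{p,H}$ for all $(p,H)$. By Lemma \ref{lemrel} we may replace $G$ with
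$G-dF$. So we may assume that each $G(\Pi;p,q)$ is homogeneous of degree $(2,2)$
in $(p,q)$, and we have to show $G=0$.\ps

\emph{Step 2: using the relation \eqref{R2}.} Fix $U=\Pi\oplus\Pi'$. The
left-hand side of \eqref{R2} has degree $4$ in $\Pi'$, whereas the right-hand
side has degree $2$ in $\Pi'$. Both sides therefore vanish:
\begin{equation}\label{threeterm}
\sum_{\{p,q\}\ \text{basis of}\ \Pi'}G(\Pi;p,q)=0.
\end{equation}
Order each of the three bases $\{p,q\}$, and complete it by a basis of $\Pi$
placed after $p$ and $q$. The semistandard tableaux containing both $p$ and $q$
twice are
$$\begin{matrix}p&p&q\\q&s\\t\end{matrix}\qquad\qquad\text{and}\qquad\qquad
\begin{matrix}p&p&s\\q&q\\t\end{matrix}$$
where $s$ and $t$ are arbitrary elements of the basis of $\Pi$. So we may write
$G(\Pi;p,q)=\alpha_{pq}(g_{pq})+\beta_{pq}(h_{pq})$ with $g_{pq}$ and $h_{pq}$ in
$\Pi\otimes\Pi$, where
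$$\alpha_{pq}(s\otimes t)=[pqt][ps][q],\qquad
\beta_{pq}(s\otimes t)=[pqt][pq][s].$$
In $\Sym(U\oplus U\oplus U)$, project onto the part which has respective degrees
$0$, $1$, $1$ in the three copies of $\Pi$. This kills $\beta_{pq}(s\otimes t)$,
and sends $\alpha_{pq}(s\otimes t)$ to $[pq]\,p'q'\cdot s''t'''$. The polynomial
$[pq]$ is nonzero and is the same for the three bases of $\Pi'$. The three
polynomials $p'q'$ are linearly independent, since they have the form $XY$,
$X(X+Y)$ and $Y(X+Y)$. So \eqref{threeterm} forces $g_{pq}=0$ for the three
bases. We have proved that $G(\Pi;p,q)$ is always in the image of $\beta_{pq}$.
\ps

\emph{Step 3: using the relation \eqref{R1}.} Fix $U=H\oplus\F_2\,p$. View the
elements of $S(U)$ as polynomials in $p',p'',p'''$ with coefficients in
$\Sym(H\oplus H\oplus H)$. For a triangle $(q,\xi)$ of $H$, let $g(q,\xi)$ be the
coefficient of $(p')^2$ in $G(\ker\xi;p,q)$. The function $g$ satisfies
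\eqref{R1}. For $s,t$ in $\ker\xi$, the coefficient of $(p')^2$ in
$\beta_{pq}(s\otimes t)$ is
$$s'\cdot q''\,(q''t'''-t''q''').$$
Apply the isomorphism \eqref{isopgl} in the second and third copies of $H$. This
polynomial becomes the element $s\otimes(q\otimes(q\wedge t))$ of
$H\otimes\pgl(H)$. Set
$$\mathfrak{n}_q=\{q\otimes\zeta\ |\ \zeta\in H^*,\ \zeta(q)=0\}
\ \subset\ \ssl(H)\simeq\pgl(H).$$
The map $t\mapsto q\otimes(q\wedge t)$ is an isomorphism from $\ker\xi$ to
$\mathfrak{n}_q$. By Step 2, we may thus view $g(q,\xi)$ as an element of
$\ker\xi\otimes\mathfrak{n}_q$, and it vanishes only if $G(\ker\xi;p,q)$ does.

Let $\eta$ be a nonzero element of $H^*$. We claim that the four subspaces
$\mathfrak{n}_q$ with $\eta(q)=1$ are in direct sum. Indeed, these four vectors
$q$ span $H$, and the only linear relation between them is that their sum is
zero. A relation $\sum_qq\otimes\zeta_q=0$ therefore forces all the $\zeta_q$ to
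be equal. If moreover $\zeta_q(q)=0$ for each $q$, this common linear form is
zero.

Fix now $q\neq 0$ in $H$, and two distinct forms $\xi_1,\xi_2$ with
$\xi_1(q)=\xi_2(q)=1$. The equations $\xi_1=\xi_2=1$ have exactly one other
solution $u$. Choose $\eta$ with $\eta(u)=0$ and $\eta(q)=1$. The elements of
$T(u,\eta)$ with first coordinate $q$ are $(q,\xi_1)$ and $(q,\xi_2)$. By the
claim, \eqref{R1} implies $g(q,\xi_1)=g(q,\xi_2)$. So $g(q,\xi)$ does not depend
on $\xi$, and it belongs to
$$\Big(\bigcap_{\xi(q)=1}\ker\xi\Big)\otimes\mathfrak{n}_q=0.$$
Hence $G=0$. This concludes the proof of Theorem \ref{thmfinite}.\qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm2}}

By the transfer, it is enough to treat $\Gamma'=\Gamma_m^+$. We deal with $m=3$
first, and then with $m=4$. Let $\lambda$ be alternating.

We claim that $\rH^*(\Gamma_m\cap P,V_\lambda)=0$ for every proper parabolic
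subgroup $P$ of $\GL_m$ over $\Q$. As $\Gamma_m$ is normal in $\GL_m(\Z)$, we may
assume that $P$ is standard, with blocks of sizes $m_1,\dots,m_r$ and unipotent
radical $N$. Then $\Gamma_m\cap P$ is the semi-direct product of
$\Gamma_L=\prod_i\Gamma_{m_i}$ and of $\Gamma_m\cap N$. The cohomology of
$\Gamma_m\cap N$ with values in $V_\lambda$ is that of the Lie algebra of $N$. By
Kostant's theorem \cite{Kos}, it is a sum of irreducible representations of the
Levi factor whose highest weights have the form $\lambda'=s(\lambda+\rho)-\rho$,
with $s$ a permutation and $\rho=(m-1,\dots,1,0)$. All the coordinates of
$\lambda+\rho$ have the same parity, so $\lambda'\equiv\lambda\bmod 2$. The group
$\Gamma_L$ has no cohomology in such a representation, for one of the following
reasons.\ps

-- If some $m_i$ is $2$, the central element $-1$ of $\Gamma_{m_i}$ acts by $-1$.

-- If all the $m_i$ are $1$, the same holds for some $i$, as $\lambda'$ has an
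odd coordinate.

-- If some $m_i$ is $3$, then $m=4$, and we apply the case $m=3$ of the theorem
and the K\"unneth formula.\ps

\noindent The claim follows from the Hochschild--Serre spectral sequence.

Applying it to $V_\lambda$ and to $V_\lambda\otimes\det$, we get
$\rH^*(\Gamma_m^+\cap P,V_\lambda)=0$. These are the cohomology groups of the
faces of the Borel--Serre boundary \cite{BS} of
$Y=\Gamma_m^+\backslash\SL_m(\R)/\SO(m)$. So this boundary has no cohomology, and
$\rH^i_c(Y,V_\lambda)=\rH^i(Y,V_\lambda)=\rH^i(\Gamma_m^+,V_\lambda)$. The
orbifold $Y$ is oriented, of dimension $n=5$ for $m=3$ and $n=9$ for $m=4$. By
Poincar\'e duality, $\rH^i(\Gamma_m^+,V_\lambda)$ is dual to
$\rH^{n-i}(\Gamma_m^+,V_\lambda^\vee)$. One of the integers $i$ and $n-i$ is at
least $\nu-1$, which is $2$ for $m=3$ and $5$ for $m=4$. We conclude by
Proposition \ref{proptop}.\qed

\subsection{Proof of Theorem \ref{thm1} and of its corollaries}

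\begin{proof}[Proof of Theorem \ref{thm1}]
Assume that the weights $w_1>\dots>w_m$ of $\pi$ are congruent modulo $2$. Choose
$\lambda$ with $\lambda_i-\lambda_{i+1}=w_i-w_{i+1}-1$. It is alternating, and
the restriction of $V_\lambda$ to $\SL_m$ is self-dual. Up to a twist by a power
of $|\det|$, the representation $\pi$ is regular algebraic in the sense of Clozel
(see \cite[\S 2.1]{CT}). By \cite[Lemme 3.14]{Clo} we thus have
$$\rH^*(\ssl_m,\SO(m);\pi_\infty\otimes V_\lambda)\neq 0.$$

Set $K=K_m(2)\times\prod_{p>2}\GL_m(\Z_p)$. As $\det K=\widehat{\Z}^\times$, we
have $\GL_m(\A)=\GL_m(\Q)\,\R_{>0}\,\SL_m(\R)\,K$. Restriction to $\SL_m(\R)$
therefore embeds the nonzero space $\pi^K$ into the space of cusp forms on
$\Gamma_m^+\backslash\SL_m(\R)$. The $(\ssl_m,\SO(m))$-cohomology of the latter
with coefficients in $V_\lambda$ injects into
$\rH^*(\Gamma_m^+,V_\lambda\otimes\mathbb{C})$, by a theorem of Borel
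\cite[\S 5]{Bor}. This contradicts Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(i) If $w$ is odd, $w\geq 11$ and $w\neq13$, then $\rS_{w+1}(\SL_2(\Z))$ is
nonzero. A level $1$ eigenform is not dihedral, so its lift to $\PGL_3$ is
cuspidal \cite{GJ}. The even $w>0$ are excluded by Theorem \ref{thm1}. The
$w\leq 10$ are excluded by \cite[Thm. F]{CL}, according to which the only
representation of $\PGL_3$ of level $1$ and motivic weight $\leq22$ has $w=11$.
For the single remaining value $w=13$ we rely on the machine computations of
\cite{AP}.

(ii) If $a-b$ is even we apply Theorem \ref{thm1}. Otherwise $a-b+1$ and $a+b+1$
are distinct even integers $\geq 16$, so there are level $1$ cuspidal eigenforms
of these two weights. By Ramakrishnan \cite{Ram}, their tensor product is a
cuspidal automorphic representation of $\PGL_4$. It has level $1$ and weights
$\pm a,\pm b$.
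\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use the notations of \cite[\S\S 2.1--2.3]{CT}. The root number of $\pi$ is the
$\varepsilon$-factor of the Langlands parameter ${\rm L}(\pi_\infty)$, and this
parameter has trivial determinant. We have $\varepsilon({\rm I}_v)=i^{v+1}$,
$\varepsilon(\varepsilon_{\mathbb{C}/\R})=i$ and
$\det{\rm I}_v=\varepsilon_{\mathbb{C}/\R}^{v+1}$. The case $m=1$ is trivial, and
$m=2$ is excluded by the determinant. For $m=3$ the parameter is
${\rm I}_{2w}\oplus\varepsilon_{\mathbb{C}/\R}$, with root number $(-1)^{w+1}$.
For $m=4$ it is ${\rm I}_{2a}\oplus{\rm I}_{2b}$, with root number
$(-1)^{a+b+1}$. By Theorem \ref{thm1}, $w$ and $a+b$ are odd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
This is the only proof in which we use \cite{Art}. Let $\pi$ be self-dual of
level $1$ with the given weights. It has even motivic weight and a weight of
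multiplicity $1$, so it is orthogonal \cite[\S 2.2]{CT}. Its central character is
trivial, so it is a simple generic parameter for the split group $\SO_6$. For
such a parameter, the multiplicity formula \cite[Thm. 1.5.2]{Art} imposes no sign
condition. It provides a discrete automorphic representation of $\SO_6$ with
nonzero $\SO_6(\widehat{\Z})$-invariants, whose Archimedean component is tempered
with infinitesimal character $(a,b,0)$. This representation is cuspidal by
\cite{Wal}. We obtain a nonzero cusp form on $\SO_6(\Z)\backslash\SO_6(\R)$.
Translating it by an element of a maximal compact subgroup, we may assume that it
is nonzero on the identity component.

The action on $\Lambda^2\Z^4$ defines an isogeny $\SL_4\rightarrow\SO_6$ over
$\Z$. By pullback we get a nonzero cusp form on $\SL_4(\Z)\backslash\SL_4(\R)$,
hence a level $1$ cuspidal representation of $\PGL_4$, with weights
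$\pm\frac{a+b}{2}$ and $\pm\frac{a-b}{2}$. The positive integers $\frac{a+b}{2}$
and $\frac{a-b}{2}$ differ by the positive even integer $b$. This contradicts
Theorem \ref{thm1}.
\end{proof}

\subsection{Complements: limits of the parity law}\label{limits}

The rank cannot be arbitrary in Theorem \ref{thm1}. Indeed, there is a level $1$
cuspidal representation of $\PGL_7$ with weights $0,\pm4,\pm8,\pm12$
(\cite{CR}, \cite[Thm. 5]{CT}). For $m=2$ and $m=6$, distinct weights congruent
modulo $2$ are excluded by the central character. So the only $m\leq 7$ for which
we do not know whether the statement holds is $m=5$. There the cusp forms
contribute in degrees $\leq\nu-2$, which is one step beyond the complex studied
here.\ps

Nor can the level $2$ be replaced by $4$. The space of cusp forms of weight $7$
for $\Gamma_1(4)$ has dimension $2$. Its eigenforms are not dihedral, because an
everywhere unramified Hecke character of $\Q(i)$ only gives rise to weights
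$\equiv1\bmod4$. Their adjoint lifts are thus cuspidal representations of
$\PGL_3$ with weights $(6,0,-6)$. They are unramified at odd primes, and at $2$
they are principal series induced from characters of conductor dividing $4$.\ps

Finally, the Ash--Pollack conjecture remains open for odd $w$. In that case the
cohomology is in general nonzero, because of the symmetric squares, and our
reduction modulo $2$ does not separate these from other possible classes.

\end{document}
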